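\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ahat}{\widehat{\alpha}_c}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\lra}{\leftrightarrow}
\renewcommand{\d}{\mathrm{d}}

\title{Sharpness of the subcritical percolation phase for the stationary voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider site percolation under the extremal stationary distributions of the voter model on $\Z^d$, $d\ge3$, whose covariances decay like $|x-y|^{2-d}$. We prove that the subcritical phase is sharp: at every density below the percolation threshold $\alpha_c$, the radius and the size of the origin's cluster have stretched exponential tails. This holds for the nearest-neighbour model and for every finite-range kernel with the symmetries of the lattice.

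\noindent More precisely, we show that $\alpha_c$ equals the critical annulus-crossing density $\ahat$. The proof combines two multi-scale recursions with a differential inequality for the effect of cutting long ancestral lines. The same inequality yields a sprinkled decoupling inequality for the voter model.

\smallskip
\noindent{\footnotesize\textbf{AMS-MSC 2020}: 60K35, 82B43}
\end{abstract}

\section{Introduction}
In the voter model on $\Z^d$, every site holds an opinion in $\{0,1\}$ and, at rate one, copies the opinion of a random nearby site. For $d\ge3$, the extremal stationary distributions form a stochastically increasing family $(\mu_\alpha)_{\alpha\in[0,1]}$, indexed by the density of ones~\cite{Lig}. Calling the sites with opinion $1$ \emph{open} gives a percolation model with non-summable correlations. It has a critical density $\alpha_c$, below which all open clusters are finite. The subcritical phase is called \emph{sharp} if connection probabilities decay rapidly for every $\alpha<\alpha_c$.

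Percolation under $\mu_\alpha$ goes back to~\cite{LS,BLM}. R\'ath and Valesin~\cite{RV} proved that $0<\alpha_c<1$ if $d\ge5$, or if $d\ge3$ and the range of interaction is large. They also obtained stretched exponential decay for small $\alpha$. The later works~\cite{RV2,ASSV} locate the threshold when a large range or fast stirring brings the model close to Bernoulli percolation. All these arguments are perturbative. To our knowledge, it has remained open in every dimension whether even the mean cluster size is finite for all $\alpha<\alpha_c$. For Bernoulli percolation, sharpness is the theorem of~\cite{Men,AB}. For two other classical models with covariances of order $|x-y|^{2-d}$, the Gaussian free field and the vacant set of random interlacements, it was proved in~\cite{DGRS} and~\cite{DGRST}. In this article we prove it for the voter model.

Our starting point is the approach of Jahnel and L\"uchtrath~\cite{JL}, which builds on that of Gou\'er\'e~\cite{Gou}. They describe the subcritical phase through annulus crossings. The crossing probability at one scale is bounded by the square of that at a smaller scale, plus additive errors for long edges and for dependence. This gives tail bounds up to the annulus-crossing threshold. They also show that this threshold can be strictly smaller than the percolation threshold when long edges occur on all scales. In the voter model, common ancestry ties together sites at all distances. We show that the effect of remote ancestry can nevertheless be paid for by a small change of $\alpha$, after which only a small additive error remains. We then run a recursion of the above type twice: once for the probability of a crossing, and once for the probability that a cluster stops growing. The second recursion is what allows us to exclude a gap between the two thresholds.

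Several further ideas come from earlier work. The plan of assuming a gap, deriving lower bounds for connection and disconnection inside it, and interpolating to a short-range model is due to Duminil-Copin, Goswami, Rodriguez and Severo~\cite{DGRS}. Comparing two derivatives goes back to~\cite{AG}, and merging clusters that are present everywhere by sprinkling to~\cite{BT}. We treat the short-range model by the method of~\cite{OSSS,DRT}, with a fractional power of the revealment as in~\cite{Mui}; see~\cite{AlB} for the planar voter model at a fixed time. Our main contributions are the differential inequality of Lemma~\ref{lem:diff} and Lemmas~\ref{lem:glue} and~\ref{lem:growth}, which take the place of the bridging constructions in~\cite{DGRS,DGRST}.

\subsection{Framework}
Let $d\ge3$. We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the Euclidean norm and $\sharp$ for cardinality. Put $B(z,r)=\{x\in\Z^d:|x-z|\le r\}$ and $\partial B(z,r)=\{x:|x-z|=r\}$, omitting $z$ if $z=0$. Fix $R\ge1$ and a probability distribution $\mathsf p$ on $B(R)\setminus\{0\}$ such that
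\begin{enumerate}[(i)]
\item $\mathsf p$ is invariant under permutations and sign changes of the coordinates, and
\item the support of $\mathsf p$ generates $\Z^d$.
\end{enumerate}
For $x,y\in\Z^d$, draw \emph{arrows} from $(x,t)$ to $(y,t)$ at the times $t>0$ of independent Poisson processes of rate $\mathsf p(y-x)$. The parameter $t$ runs into the past of the voter model. The \emph{lineage} of $(x,t)$ is the path that starts from $x$ at time $t$ and follows every arrow it meets afterwards. The lineage of a site $x$ is that of $(x,0)$. Lineages are coalescing random walks. Two sites belong to the same class if their lineages eventually meet. Colouring the classes independently, with $1$ with probability $\alpha$ and with $0$ otherwise, produces a configuration $\xi$ of law $\mu_\alpha$, see~\cite{RV}.

The measure $\mu_\alpha$ is invariant under the symmetries of the lattice. It is also \emph{associated}, meaning that increasing events are positively correlated. This follows from Harris' theorem~\cite{Har,Lig}, which states that attractive single-site flip dynamics preserve association.

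An event is \emph{local} if it depends on $\xi$ at finitely many sites. We write $U\lra V$ if a nearest-neighbour path of open sites joins $U$ to $V$, and $\cC$ for the open cluster of the origin. The constants $c,C>0$ may change from line to line.

\subsection{Main result}
We compare the critical density and the critical annulus-crossing density,
\[
\alpha_c=\inf\{\alpha:\mu_\alpha(\sharp\cC=\infty)>0\},\qquad
\ahat=\inf\Big\{\alpha:\liminf_{r\to\infty}\mu_\alpha\big(B(r)\lra\partial B(2r)\big)>0\Big\}.
\]
An infinite cluster at the origin crosses every annulus, so $\ahat\le\alpha_c$.

\medskip
\begin{theorem}[Sharpness]\label{thm:sharp}
Let $d\ge3$ and let $\mathsf p$ be as above.
\begin{enumerate}[(i)]
\item We have $\ahat=\alpha_c$.
\item For every $\alpha<\alpha_c$ there are $c,C>0$ such that, for all $n\ge1$,
\[
\mu_\alpha\big(0\lra\partial B(n)\big)\le Ce^{-n^c}\qquad\text{and}\qquad\mu_\alpha(\sharp\cC\ge n)\le Ce^{-n^c}.
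\]
\end{enumerate}
\end{theorem}

\medskip
\begin{remark}~
\begin{enumerate}[(a)]
\item In particular, all moments of $\sharp\cC$ are finite below $\alpha_c$. Hence $\alpha_c$ is also the threshold at which the mean cluster size becomes infinite.
\item We do not identify the optimal exponent in (ii), and we make no claim about the phase $\alpha\ge\alpha_c$.
\end{enumerate}
\end{remark}

Our second result plays the role of the mixing assumption in~\cite{JL}. Inequalities of this form are familiar from random interlacements~\cite{Szn}.

\medskip
\begin{theorem}[Decoupling]\label{thm:mix}
Let $\gamma=1/(500d^2)$ and let $I\subset(0,1)$ be compact. The following holds for all large $r$ and all $\alpha\in I$. If $A_1,A_2$ are increasing events depending on finite sets $\Lambda_1,\Lambda_2$ at distance at least $r$, then
\[
\mu_\alpha(A_1\cap A_2)\le\mu_{\alpha+r^{-\gamma}}(A_1)\,\mu_{\alpha+r^{-\gamma}}(A_2)+(\sharp\Lambda_1+\sharp\Lambda_2)\,e^{-r^\gamma}.
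\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:proofs}.

\subsection{Examples}
\paragraph{The nearest-neighbour model}
Let $\mathsf p$ be uniform on the $2d$ neighbours of the origin. For $d\ge5$ we have $\alpha_c\in(0,1)$ by~\cite[Theorem~1.1]{RV}. Theorem~\ref{thm:sharp} extends the decay proved there for small densities to all of $(0,\alpha_c)$. For $d\in\{3,4\}$ the theorem applies as well. It does not decide whether $\alpha_c>0$, but shows that this is equivalent to $\ahat>0$.

\paragraph{The spread-out model}
Let $\mathsf p$ be uniform on the punctured $\ell^1$-ball of radius $R$. For every $d\ge3$ and large $R$ we have $\alpha_c\in(0,1)$~\cite{RV}, and $\alpha_c$ tends to the Bernoulli site threshold as $R\to\infty$~\cite{RV2}. Theorem~\ref{thm:sharp} gives rapid decay up to the exact threshold for each fixed $R$, in particular in dimension three.

\section{Proofs}\label{sec:proofs}
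In Section~\ref{sec:mix} we compare $\mu_\alpha$ with a truncated model and prove Theorem~\ref{thm:mix}. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}. Throughout, all densities lie in an interval $[a,1-a]$ with $a>0$ fixed. Constants, and the meaning of `large', may depend on $d$, $\mathsf p$ and $a$.

\subsection{Proof of Theorem~\ref{thm:mix}}\label{sec:mix}
For a large real number $T$, set
\[
\eps=\frac1{50d^2},\quad k=101d^3,\quad u=T^\eps,\quad \ell=\lceil T^2\rceil,\quad L=R\ell,\quad \kappa(t)=\frac uT\Big(\frac tT\Big)^k .
\]
Keep the arrows up to time $T$. On each line $\{x\}\times(0,T)$, place \emph{crosses} according to an independent Poisson process of intensity $\kappa(t)\,\d t$, and add a \emph{terminal} cross at $(x,T)$. Every cross $\tau$ gets an independent Bernoulli$(\alpha)$ colour $\chi(\tau)$. Lineages ignore the crosses and run until time $T$. The \emph{source} $\sigma(x,t)$ is the first cross on the lineage of $(x,t)$, the starting point included. The \emph{truncated model} is
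\[
\xi(x)=\chi(\sigma(x,0)).
\]
We write $\P=\P_{T,\alpha}$ for the underlying measure. Arrows and coloured crosses are called \emph{marks}. The \emph{column} $x$ consists of the arrows leaving $x$ and the coloured crosses at $x$. Different columns are independent.

For a local event $A$, the probability $\P_{T,\alpha}(A)$ is determined by finitely many coalescing and killed walks with bounded smooth rates. It is therefore continuously differentiable in $(T,\alpha)$. Since $T/u\to\infty$ and $\int_0^{T/u}\kappa(t)\,\d t\to0$, it converges to $\mu_\alpha(A)$ as $T\to\infty$, uniformly in $\alpha$.

The expected number of chains of $j$ consecutive arrows with increasing times, starting from a given site, is $T^j/j!$. For $j=\ell$ this is at most $e^{-\ell}$. Consequently,
\begin{equation}\label{eq:loc}
\text{up to an event of probability $e^{-\ell}$, $\xi(x)$ equals a function of the columns in $B(x,L)$.}
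\end{equation}
The analogue of a long edge is the event
\[
F(z,r)=\{\text{some lineage started in $B(z,r)\times[0,T]$ makes at least $\ell$ jumps}\}.
\]
It depends on the columns in $B(z,r+L)$ and has probability at most $\sharp B(r)e^{-\ell}$. Since jumps have length at most $R$,
\begin{equation}\label{eq:stay}
\text{off $F(z,r+2L)$, every lineage that visits $B(z,r)$ lies entirely in $B(z,r+L)$.}
\end{equation}

Let $A$ be an increasing local event. A cross is \emph{pivotal} if changing its colour changes $\1_A$. A box is \emph{pivotal} if $A$ occurs when all its sites are opened and fails when they are all closed. By Russo's formula, applied to the colours,
\begin{equation}\label{eq:russo}
\partial_\alpha\P(A)=\E\,\sharp\{\text{pivotal crosses}\}.
\end{equation}
Let $Q_x$ be the event that $\sigma(x,t)$ is pivotal for some $t\in[0,T]$. Put $J_x=\P(Q_x)$ and $J=\sum_xJ_x$. The bound $T^j/j!$ shows that $J<\infty$. Let $\Inf_x$ be the probability that resampling column $x$ changes $\1_A$.

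\medskip
\begin{lemma}\label{lem:inf}
For large $T$ and every increasing local event $A$,
\[
\text{(i)}\ \ \sum_z\P\big(Q_z\cap F(z,7L)\big)\le e^{-\ell}J,\qquad
\text{(ii)}\ \ J\le CL^d\,\partial_\alpha\P(A),\qquad
\text{(iii)}\ \ \Inf_x\le6TJ_x .
\]
\end{lemma}

\begin{proof}
(i) Let $\omega$ be the configuration of marks. Fix a chain $\pi$ of arrows from $(x_{i-1},t_i)$ to $(x_i,t_i)$, where $t_1<\dots<t_\ell$. We claim that
\begin{equation}\label{eq:chain}
\P(\omega\cup\pi\in Q_z)\le a^{-2\ell}\big(J_z+J_{x_0}+\dots+J_{x_\ell}\big).
\end{equation}
Condition on the positions of the marks of $\omega$. Let $S$ be the set of sources in $\omega$ of the $2\ell$ endpoints of the arrows of $\pi$. For any space-time point, either its sources in $\omega$ and in $\omega\cup\pi$ coincide, or both lie in $S$. Write $f$ and $f_\pi$ for $\1_A$ as a function of the colours, in $\omega$ and in $\omega\cup\pi$ respectively. Both functions are increasing, and they agree when $S$ is monochromatic.

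Suppose that $\tau$ is the source of $(z,t)$ in $\omega\cup\pi$ and is pivotal for $f_\pi$ at the colouring $\chi$. Let $\chi^0$ and $\chi^1$ be obtained by giving all of $S$ the colour $0$ and $1$, respectively. If $f(\chi^0)\ne f(\chi^1)$, then some recolouring of $S$ makes a cross of $S$ pivotal for $f$. Otherwise $f_\pi$ is constant under recolourings of $S$. Then $\tau\notin S$, so $\tau$ is also the source of $(z,t)$ in $\omega$. By monotonicity, $\tau$ is pivotal for $f$ at $\chi^1$ if the constant is $0$, and at $\chi^0$ if it is $1$. In all cases some recolouring of $S$ puts $\omega$ in $Q_z\cup\bigcup_iQ_{x_i}$. Each colouring of $S$ has probability at least $a^{2\ell}$, which gives~\eqref{eq:chain}.

On $F(z,7L)$ such a chain is present with $x_0\in B(z,7L)$. By Mecke's equation~\cite{LP} and~\eqref{eq:chain}, the sum in (i) is at most $\sharp B(7L)\,(\ell+2)\,a^{-2\ell}\,(T^\ell/\ell!)\,J$. This is at most $e^{-\ell}J$ for large $T$.

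(ii) On $Q_z\setminus F(z,7L)$ there is a pivotal cross within distance $L$ of $z$. Hence $J\le\sharp B(L)\,\partial_\alpha\P(A)+e^{-\ell}J$ by (i) and~\eqref{eq:russo}.

(iii) Inserting a mark at $(x,t)$ can only change sites whose source is $\sigma(x,t)$. If this changes $\1_A$, then $\sigma(x,t)$ is pivotal by monotonicity. The Poincar\'e inequality for Poisson processes~\cite{LP} bounds the variance by the integrated mean square effect of inserting one point. The marks of a column have total intensity at most $T+u$, and the terminal colour contributes at most $J_x$. So the expected variance of $\1_A$ given all other columns is at most $(T+u+1)J_x\le3TJ_x$. This expected variance equals $\Inf_x/2$.
\end{proof}

Let $\overline Y_t$ be the set of positions at time $t$ of the lineages of all sites. Let $Y_t\subset\overline Y_t$ be the positions of those that have met no cross before time $t$. For $s\le t$, the \emph{family} of $(y,t)$ at time $s$ is the set of $x$ such that the lineage of $(x,s)$ passes through $(y,t)$. We use the estimate
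\begin{equation}\label{eq:BG}
\P(y\in\overline Y_t)\le C/t
\end{equation}
of Bramson and Griffeath~\cite{BG}; see~\cite{BCL} for general kernels. The next lemma collects two standard facts. The negative correlation behind (i) goes back to~\cite{Arr,BK}.

\medskip
\begin{lemma}\label{lem:crw}
Let $0<t\le T$.
\begin{enumerate}[(i)]
\item For finite $\Lambda$ and $m\in\mathbb N$, we have $\P(\sharp(\Lambda\cap\overline Y_t)\ge m)\le\big(C\sharp\Lambda/(tm)\big)^m$.
\item The family of $(y,T)$ at time $t$ has more than $uT$ elements with probability at most $2e^{-u/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take distinct $y_1,\dots,y_m$ and follow the families of the points $(y_i,t)$ as time decreases to $0$. They are disjoint. The conditional probability that the $i$-th family is non-empty at time $0$ is a martingale, and it is an increasing function of that family. An arrow affects at most two families, and if it affects two, it enlarges one and reduces the other. So the product of these martingales is a supermartingale. By~\eqref{eq:BG}, $\P(y_1,\dots,y_m\in\overline Y_t)\le(C/t)^m$. Now sum over the subsets of $\Lambda$ of size $m$.

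(ii) The size $N_s$ of the family at time $T-s$ jumps by $+1$ and by $-1$ at equal rates, each at most $N_s$. Hence $(1+1/(T+s))^{N_s}$ is a supermartingale. Thus $\E(1+1/(2T))^{N_{T-t}}\le2$, and Markov's inequality applies.
\end{proof}

A cross inserted at $(x,t)$ replaces an inherited colour by a fresh one. We now quantify the difference. Let $\mathcal G_{x,t}$ be generated by the marks before time $t$, by the lineages of the points $(y,t)$ with $y\in Y_t\setminus\{x\}$, each stopped at its source, and by the colours of these sources. Off the revealed paths, the marks after time $t$ are still Poisson. Given $\mathcal G_{x,t}$, the lineage of $(x,t)$ is therefore a random walk meeting crosses at rate $\kappa$, until it joins a revealed path.

Let $h_{x,t}(\tau)$ be the conditional probability that it joins a revealed path with source $\tau$, before meeting a cross and before its $\ell$-th jump. These weights do not depend on the colours and sum to at most one. A cross met before joining has a fresh colour. Hence
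\begin{equation}\label{eq:bias}
\big|\E[\alpha-\chi(\sigma(x,t))\mid\mathcal G_{x,t}]\big|\le|b(x,t)|+e^{-\ell},\qquad\text{where}\quad b(x,t)=\sum_\tau h_{x,t}(\tau)\,(\alpha-\chi(\tau)).
\end{equation}
Let $Y_t^z$ be the set of $x\in Y_t\cap B(z,L)$ for which $\sigma(x,t)$ lies in column $z$. Define
\[
W_z=\1\{z\in Y_T\}+\frac{k+1}T\int_0^T\kappa(t)\sum_{x\in Y_t^z}\big(|b(x,t)|+e^{-\ell}\big)\,\d t .
\]
We always have $W_z\le CL^d$.

\medskip
\begin{lemma}\label{lem:W}
For large $T$, we have $\P(W_z>T^{-1-\eps})\le T^Ce^{-cu}$.
\end{lemma}

\begin{proof}
Take $z=0$ and put $t_0=\lceil T/u\rceil$. Call the lineages of the sites in $B(3L)$ \emph{near}. We may assume that $F(0,4L)$ fails. By~\eqref{eq:stay}, only near lineages then enter the definition of $W_0$, and all near lineages stay in $B(4L)$. Each of the following statements fails with probability at most $T^Ce^{-cu}$.
\begin{enumerate}[(a)]
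\item Every near lineage meets a cross before time $T$ and jumps at most $u$ times in each interval $[j,j+1]$, $j\in\mathbb N_0$. Column $0$ has at most $u$ crosses.
\item For all integers $j\in[t_0,T]$ and all $y\in B(4L)$, we have $\sharp(\overline Y_j\cap B(y,t_0^{1/d}))\le u$.
\item The difference of any two near lineages spends time at most $u$ at each non-zero site.
\item For each $y\in B(4L)$, the family of $(y,T)$ at time $t_0$ contains at most $u^3$ points of $\overline Y_{t_0}$.
\item The set of $(x,t)\in B(L)\times[0,T)$ with $|b(x,t)|>u\max_\tau h_{x,t}(\tau)^{1/2}$ has total length at most one.
\end{enumerate}
Here (a) follows from Poisson tail bounds, as $\int_0^T\kappa(t)\,\d t=u/(k+1)$, and (b) from Lemma~\ref{lem:crw}(i). In (c), the difference is a transient walk until it hits zero, so its occupation times have exponential tails. Statement (d) follows from both parts of Lemma~\ref{lem:crw}, since the family is independent of $\overline Y_{t_0}$. For (e), Hoeffding's inequality for the colours bounds the probability for each $(x,t)$ by $2e^{-2u^2}$, and we apply Markov's inequality to the length.

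Assume (a)--(e). We show that $W_0\le CT^{-1}u^{-2}$, which suffices. The indicator in $W_0$ vanishes by (a). The times $t\le t_0$ contribute at most $CT^{-1}L^du^{-k}\le CT^{-1}u^{-2}$. The term $e^{-\ell}$ and the exceptional set in (e) contribute at most $CuT^{-2}$.

Lineages with the same source coincide at time $T$. By (d), at each time $t\ge t_0$ at most $u^3$ points of $Y_t$ therefore share the source of a given near lineage. With (a), the points $(x,t)$ with $t\ge t_0$ and $x\in Y^0_t$ lie on at most $u^4$ near lineages. Call such a point \emph{isolated} if $Y_t\cap B(x,u^{42})=\{x\}$.

\emph{Isolated points.} Let $(x,t)$ be isolated and put $s=u^{40}$. A random walk started at $(x,t)$ makes at most $us$ jumps by time $t+s$, except with probability $e^{-u}$. By (a), it then cannot reach a revealed near lineage by time $t+s$, since $3Rus<u^{42}$. During $[t+j,t+j+1]$, the revealed paths with a given source occupy at most $Cu^4$ sites. The walk visits a given site in this interval with probability at most $Cj^{-3/2}$. Summing over $j\ge\lfloor s\rfloor$ gives $\max_\tau h_{x,t}(\tau)\le Cu^{-16}$. Outside the exceptional set in (e), we get $|b(x,t)|\le Cu^{-7}$. These points contribute at most $CT^{-1}\cdot u\cdot u^4\cdot u^{-7}=CT^{-1}u^{-2}$.

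\emph{Other points.} Fix one of the $u^4$ lineages and cut $[t_0,T]$ into windows of length $w=\lceil u^{45d}\rceil$, the last possibly shorter. A near lineage that comes within distance $u^{42}$ of it during a window is, at the start of that window, within distance $u^{42}+2Ruw\le t_0^{1/d}$ of it. By (b), at most $u$ distinct paths do so in each window. By (c), each of them spends time at most $Cu^{1+42d}$ at a distance in $[1,u^{42}]$. The fixed lineage is thus non-isolated for a total time of at most $C(T/w)u^{2+42d}\le CTu^{-7}$. Since $|b|\le1$ and $\kappa\le u/T$, these points contribute at most $CT^{-1}u^{-2}$ as well.
\end{proof}

\medskip
\begin{lemma}\label{lem:diff}
For large $T$ and every increasing local event $A$,
\[
|\partial_T\P_{T,\alpha}(A)|\le2T^{-1-\eps}\,\partial_\alpha\P_{T,\alpha}(A)+e^{-\sqrt u}\sum_z\P_{T,\alpha}\big(B(z,6L)\text{ is pivotal}\big).
\]
\end{lemma}

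\begin{proof}
The parameter $T$ enters through the time horizon and through $\kappa$. To first order, raising the horizon lets each terminal colour be overwritten by another one at rate one; additional crosses leave the terminal colours independent. This part of the derivative is bounded in absolute value by $\sum_z\P((z,T)\text{ is pivotal})$. A pivotal terminal cross requires $z\in Y_T$.

Let $Q_{x,t}$ be the event that a cross inserted at $(x,t)$ would be pivotal. By the Margulis--Russo formula for Poisson processes~\cite{LP}, the other part of the derivative is
\[
\sum_x\int_0^T\partial_T\kappa(t)\;\E\big[\1_{Q_{x,t}}\big(\alpha-\chi(\sigma(x,t))\big)\big]\,\d t,\qquad\text{where}\quad|\partial_T\kappa|\le\frac{k+1}T\kappa .
\]
The event $Q_{x,t}$ is $\mathcal G_{x,t}$-measurable, so~\eqref{eq:bias} applies. On $Q_{x,t}$ we have $x\in Y_t$, and $\sigma(x,t)$ is pivotal by monotonicity. If this source is further than $L$ from $x$, then $Q_x\cap F(x,7L)$ occurs. Let $Q_z^\circ\subset Q_z$ be the event that column $z$ contains a pivotal cross, and let $V_z=\{W_z>T^{-1-\eps}\}$. Using~\eqref{eq:russo} and $W_z\le CL^d$, we obtain
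\begin{align*}
|\partial_T\P(A)|&\le\sum_z\E[W_z\1_{Q_z^\circ}]+C\sum_z\P\big(Q_z\cap F(z,7L)\big)\\
&\le T^{-1-\eps}\partial_\alpha\P(A)+CL^d\sum_z\P\big(Q_z\cap F(z,7L)\big)+CL^d\sum_z\P\big((Q_z^\circ\cap V_z)\setminus F(z,7L)\big).
\end{align*}
By Lemma~\ref{lem:inf}, the middle term is at most $T^{-1-\eps}\partial_\alpha\P(A)$.

By~\eqref{eq:stay}, the event in the last sum implies the following two events. The first is $V_z\setminus F(z,4L)$, which depends only on the columns in $B(z,5L)$. The second is that no lineage of a site outside $B(z,6L)$ enters $B(z,5L)$ and that $B(z,6L)$ is pivotal. This depends only on the remaining columns. The two events are therefore independent, and Lemma~\ref{lem:W} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Put $\delta_T=\int_T^\infty3t^{-1-\eps}\,\d t=3T^{-\eps}/\eps$. Let $A$ be increasing and depend on a finite set $\Lambda$. A pivotal box must meet $\Lambda$, so the sum in Lemma~\ref{lem:diff} is at most $CL^d\sharp\Lambda$. Integrating the derivative of $t\mapsto\P_{t,\alpha\pm\delta_t}(A)$ over $[T,\infty)$ gives, for large $T$,
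\begin{equation}\label{eq:compare}
\P_{T,\alpha-\delta_T}(A)-\sharp\Lambda\,e^{-T^{\eps/3}}\le\mu_\alpha(A)\le\P_{T,\alpha+\delta_T}(A)+\sharp\Lambda\,e^{-T^{\eps/3}}.
\end{equation}
Now take $T=r^{1/3}$, so that $2L<r$. Apply the upper bound in~\eqref{eq:compare} to $A_1\cap A_2$, factorise by~\eqref{eq:loc}, and apply the lower bound to each factor. The density increases by $2\delta_T\le r^{-\gamma}$, and the total error is at most $C(\sharp\Lambda_1+\sharp\Lambda_2)\exp(-r^{\eps/9})$. As $\gamma=\eps/10$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}
We begin with the recursion of~\cite{Gou,JL}.

\medskip
\begin{lemma}\label{lem:decay}
The bounds of Theorem~\ref{thm:sharp}(ii) hold for all $\alpha<\ahat$.
\end{lemma}

\begin{proof}
Write $q(r,\alpha)=\mu_\alpha(B(r)\lra\partial B(2r))$. Cover each of $\partial B(10r)$ and $\partial B(20r)$ by a bounded number of boxes $B(z,r)$ centred on it. An open path between the two spheres yields $B(z,r)\lra\partial B(z,2r)$ for one centre on each. By Theorem~\ref{thm: mix-placeholder}
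\end{proof}
\end{document}
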